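\documentclass{amsart}

\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Sch}{\mathfrak{S}}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[Finitely presented abelian-by-polycyclic groups]{On the finite presentability of extensions of abelian $p$-groups by polycyclic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the finitely presented groups among the finitely generated extensions $G$ of an abelian $p$-group $A$ by a polycyclic-by-finite group $Q$. The group $G$ is finitely presented if and only if $Q/C_Q(A)$ is virtually nilpotent of class at most $2$ and $A\otimes A$ is finitely generated under the diagonal action of $Q$. The proof goes through an extension of the Bieri-Strebel tameness condition to modules over nilpotent groups. We show that this condition implies finite presentability for every finitely generated abelian-by-nilpotent group, split or not, and that it is also necessary when the abelian normal subgroup is a $p$-group.
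\end{abstract}

\maketitle

\section{Introduction}

In \cite{Hall} Hall showed that a finitely generated abelian-by-polycyclic group satisfies the maximal condition on normal subgroups, though it need not be finitely presented. In the metabelian case the finitely presented groups were characterized by Bieri and Strebel \cite{B-S}. If $G$ is a finitely generated extension of an abelian group $A$ by an abelian group $Q$, then $G$ is finitely presented if and only if $A$ is \emph{tame}, i.e.\ for every non-zero homomorphism $\chi:Q\to\R$ the module $A$ is finitely generated over at least one of the monoids $\{\chi\geq 0\}$ and $\{\chi\leq 0\}$. For modules of prime exponent, tameness is equivalent to finite generation of $A\otimes A$ under the diagonal action \cite{B-G1}.

The corresponding problem for nilpotent or polycyclic $Q$ has been studied since then. Robinson and Strebel \cite{R-S} constructed finitely presented abelian-by-nilpotent groups that are not nilpotent-by-abelian-by-finite. Brookes, Roseblade and Wilson \cite{BRW} proved that finitely presented abelian-by-polycyclic groups are virtually nilpotent-by-nilpotent, and Brookes \cite{Brookes} showed that the top factor can be taken of class at most $2$. Brookes and Groves introduced geometric invariants for modules over nilpotent groups and quantum tori and obtained further restrictions \cite{Br-G1, Br-G2}. In the other direction, Groves and Strebel \cite{G-S} realized every finitely generated nilpotent group of class $2$ as the Fitting quotient of a finitely presented abelian-by-nilpotent group. To our knowledge no necessary and sufficient condition has been available, even for $A$ of prime exponent and $Q$ of class $2$.

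Our main result solves the problem when $A$ is a $p$-group, for a prime $p$.

\begin{theorem}\label{main}
Let $G$ be a finitely generated group with an abelian normal $p$-subgroup $A$ such that $Q=G/A$ is polycyclic-by-finite. Then $G$ is finitely presented if and only if
\begin{enumerate}
\item[(i)] $Q/C_Q(A)$ has a subgroup of finite index that is nilpotent of class at most $2$, and
\item[(ii)] $A\otimes_{\Z}A$ is a finitely generated $\Z Q$-module under the diagonal action.
\end{enumerate}
\end{theorem}

The necessity of (i) comes from the theorem of Brookes. The main point is that the two conditions are sufficient, and we prove this by way of a geometric condition.

Let $H$ be a group and $\xi:H\to\R$ a homomorphism. We call a $\Z H$-module $M$ \emph{$\xi$-torsion} if every $m\in M$ is an integral linear combination of elements $hm$ with $\xi(h)>0$. An \emph{invariant character} of a group $Q$ is a pair $(H,\xi)$, where $H$ is a normal subgroup of $Q$ and $\xi:H\to\R$ is a homomorphism, possibly zero, that is invariant under conjugation by $Q$. It is \emph{maximal} if it does not extend to an invariant character defined on a larger normal subgroup.

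A module $A$ over a finitely generated nilpotent group $Q$ is \emph{centrally tame} if, for every maximal invariant character $(H,\xi)$ with $\xi\neq0$, the $\Z H$-module $A$ is $\xi$-torsion or $(-\xi)$-torsion. For abelian $Q$ maximality means $H=Q$, and for finitely generated $A$ we recover the definition of Bieri and Strebel. The next theorem has no restriction on $A$ or on the extension.

\begin{theorem}\label{suff}
Let $G$ be a finitely generated group with an abelian normal subgroup $A$ such that $Q=G/A$ is nilpotent. If $A$ is centrally tame, then $G$ is finitely presented.
\end{theorem}

\begin{theorem}\label{nec}
Let $Q$ be a finitely generated nilpotent group and let $A$ be a finitely generated $\Z Q$-module that is a $p$-group. Suppose that $A\otimes A$ is finitely generated under the diagonal action. If $(H,\xi)$ is a maximal invariant character with $\xi\neq 0$ and $Q/H$ abelian, then $A$ is $\xi$-torsion or $(-\xi)$-torsion.
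\end{theorem}

We obtain the following version of the Bieri-Strebel theorem.

\begin{corollary}\label{cor-nil}
Let $G$ be a finitely generated extension of an abelian $p$-group $A$ by a nilpotent group $Q$. Then $G$ is finitely presented if and only if $A$ is centrally tame. If $Q$ has class at most $2$, these conditions are also equivalent to each of the following:
\begin{enumerate}
\item[(a)] $G$ is of type $FP_2$;
\item[(b)] $A\wedge A$ is finitely generated under the diagonal action;
\item[(c)] $A\otimes A$ is finitely generated under the diagonal action.
\end{enumerate}
\end{corollary}

\begin{corollary}\label{cor-sub}
Let $G$, $A$ and $Q$ be as in Theorem \ref{main}, with $G$ finitely presented. Let $B$ be a subquotient of a finite direct power of the module $A$. Then every extension of $B$ by $Q$ inducing the given action is finitely presented.
\end{corollary}

We do not know whether the converse of Theorem \ref{suff} holds for arbitrary abelian $A$, so in that generality the problem remains open. The criterion of Theorem \ref{main} does not extend as it stands. For example, if $\Z$ acts on $A=\Z[1/6]$ via multiplication by $2/3$, then $A\otimes A$ is cyclic, but $A\rtimes\Z$ is not finitely presented by \cite{B-S}.

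Sections \ref{prel1} and \ref{prel2} are preliminary. In Section \ref{appl} we deduce Theorem \ref{main} and the corollaries from Theorems \ref{suff} and \ref{nec}, and give an example. Theorem \ref{nec} is proved in Section \ref{pf-nec} and Theorem \ref{suff} in Section \ref{pf-suff}.

\section{Preliminaries on valuations and torsion modules}\label{prel1}

All modules are left modules. In this section $K$ is a polycyclic group and $\psi:K\to\R$ is a homomorphism. The ring $\Z K$ is Noetherian \cite{Hall}.

For $u\in(\Z K)^r$ let $v_\psi(u)$ be the least value of $\psi$ on the supports of the coordinates of $u$, with $v_\psi(0)=\infty$. Let $\ini_\psi(u)$ be the sum of the terms at which this value is attained. Thus $M$ is $\psi$-torsion if and only if every $m\in M$ satisfies $m=\lambda m$ for some $\lambda\in\Z K$ with $v_\psi(\lambda)>0$. We need a form of the division algorithm for standard bases in which $\psi$ need not be discrete.

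\begin{lemma}\label{basis}
Let $U$ be a submodule of $(\Z K)^r$. There are $g_1,\dots,g_t\in U$ with $v_\psi(g_i)=0$ such that every $u\in U$ has the form $\sum_i\lambda_ig_i$ with $v_\psi(\lambda_i)\geq v_\psi(u)$ for all $i$.

Consequently, for a $\Z K$-linear map $d:(\Z K)^s\to(\Z K)^r$ there is $C\geq0$ such that every $u\in\operatorname{im}d$ equals $d(y)$ for some $y$ with $v_\psi(y)\geq v_\psi(u)-C$.
\end{lemma}

\begin{proof}
We may assume $\psi\neq0$. Put $v=v_\psi$ and $K_0=\ker\psi$. The elements $\ini_\psi(u)$ with $u\in U$ and $v(u)=0$, together with $0$, form a submodule of $(\Z K_0)^r$. Choose finitely many $g_i\in U$ whose initial forms generate it. Let $T\subseteq\psi(K)$ be a finite non-empty set of positive numbers that contains all positive values of $\psi$ on the supports of the $g_i$.

Let $e_1,\dots,e_k$ be a basis of the abelian group $\psi(K)$. Choose $n$ so that the numbers $n\tau\pm e_j$, with $\tau\in T$, are all positive, and let $\overline P$ be the monoid generated by these numbers and by $T$. For each $b\in\psi(K)$ we have
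\begin{equation}\label{absorb}
b+\tau_1+\dots+\tau_m\in\overline P\quad\hbox{for all large $m$ and all }\tau_1,\dots,\tau_m\in T,
\end{equation}
since some $\tau$ is repeated many times. Let $P=\psi^{-1}(\overline P)$. The ring $\Z P$ is obtained from $\Z K_0$ by adjoining finitely many elements, each of which normalizes the preceding ring. It is therefore Noetherian, by the Hilbert basis theorem for skew polynomial rings. Add to the $g_i$ a finite set of non-zero generators of the $\Z P$-module $U\cap(\Z P)^r$, each multiplied by a group element so as to have value $0$.

It suffices to treat $u\in U$ with $v(u)=0$. Repeatedly cancel the initial form by subtracting a combination of the original $g_i$ with coefficients of non-negative value. The values of $\psi$ on the support of each remainder have the form $b+\tau_1+\dots+\tau_m$, where $b$ is a value on the support of $u$. Only finitely many such numbers lie below a given bound. Hence the values $v$ of the remainders tend to infinity, and by (\ref{absorb}) some remainder lies in $U\cap(\Z P)^r$. This proves the first statement. For the second take $U=\operatorname{im}d$ and choose preimages of the $g_i$.
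\end{proof}

\begin{lemma}\label{torsion}
\begin{enumerate}
\item[(a)] The class of $\psi$-torsion modules is closed under submodules, quotients, extensions and sums.
\item[(b)] If $M$ is generated by $m_1,\dots,m_r$ and $m_i=\sum_j\lambda_{ij}m_j$ with $v_\psi(\lambda_{ij})>0$ for all $i,j$, then $M$ is $\psi$-torsion.
\item[(c)] Suppose that $K$ is normal in a group that acts on $M$, and let $\gamma$ be an element of that group. Put $\psi^\gamma(g)=\psi(\gamma g\gamma^{-1})$. If a $\Z K$-submodule $M'$ is $\psi$-torsion, then $\gamma^{-1}M'$ is $\psi^\gamma$-torsion.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) holds because the elements $1-\lambda$ with $v_\psi(\lambda)>0$ form a multiplicative set, and (c) follows by conjugating $\lambda$.

For (b) let $m\in M$. Iterating the given relations, we can write $m=\sum_j\mu_jm_j$ with all $v_\psi(\mu_j)$ as large as we like. The vector $(\mu_j)$ lies in the preimage of $\Z Km$ in $(\Z K)^r$. This preimage is generated by a fixed lift $u_0$ of $m$ and finitely many relations $u_1,\dots,u_l$ among the $m_j$. By Lemma \ref{basis} we can write $(\mu_j)=\sum_iy_iu_i$ with $v_\psi(y_0)>0$. Then $m=y_0m$.
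\end{proof}

\section{Preliminaries on nilpotent groups and abelian-by-polycyclic groups}\label{prel2}

\begin{lemma}\label{maximal}
Let $(H,\xi)$ be an invariant character of a nilpotent group $Q$ and let $N=\ker\xi$. Then $(H,\xi)$ is maximal if and only if $H/N$ is the centre of $Q/N$. In this case $Q/N$ is torsion-free.
\end{lemma}

\begin{proof}
The subgroup $H/N$ is central in $Q/N$. As $\R$ is divisible, $\xi$ extends to the preimage of the centre, and any such extension is invariant. This gives one implication.

Conversely, suppose that $\xi$ has an invariant extension to a normal subgroup $H'>H$. Choose $y\in H'\setminus H$ central modulo $H$. Then $[y,Q]\leq N$, so $H/N$ is not the whole centre. Finally, a nilpotent group with torsion-free centre is torsion-free.
\end{proof}

In particular, if $Q$ has class at most $2$ then $Q/H$ is abelian for every maximal invariant character $(H,\xi)$.

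Let $G$ be a finitely generated extension of an abelian group $A$ by a polycyclic-by-finite group $Q$. Then $A$ is a Noetherian $\Z Q$-module, so it has finite exponent if it is a $p$-group. If $G$ is of type $FP_2$, then $A\wedge A=H_2(A,\Z)$ is a subquotient of a finitely generated free $\Z Q$-module, and so is finitely generated.

\begin{theorem}\cite{Brookes}\label{brookes}
A finitely presented abelian-by-polycyclic group has a subgroup of finite index that is an extension of a nilpotent group by a nilpotent group of class at most $2$.
\end{theorem}

We use this theorem only for the ``only if'' part of Theorem \ref{main} and its consequences. The proofs of Theorems \ref{suff} and \ref{nec} do not depend on it.

\begin{lemma}\label{wedge}
Let $Q$ be a finitely generated nilpotent group and $A$ a finitely generated $\Z Q$-module. If $A\wedge A$ is finitely generated under the diagonal action, then so is $A\otimes A$.
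\end{lemma}

\begin{proof}
Let $1=Z_0\leq\dots\leq Z_c=Q$ be a central series and put
\[
D_j=\{(u,u')\in Q\times Q\mid u^{-1}u'\in Z_j\}.
\]
Then $D_0$ is the diagonal, $D_j$ is normal in $D_{j+1}$, and $D_{j+1}/D_j\simeq Z_{j+1}/Z_j$. The module $M=A\otimes A$ is finitely generated over $D_c=Q\times Q$. We show that finite generation over $D_{j+1}$ implies finite generation over $D_j$.

Let $\sigma$ interchange the two factors of $M$. Then $M^-=(1-\sigma)M$ is an image of $A\wedge A$, so it is finitely generated over $D_0$. For $g\in Q$ and $m\in M$ we have
\[
(g,1)m-(1,g)m=(1-\sigma)(g,1)m-(1,g)(1-\sigma)m .
\]
Thus for $\theta=(g,g^{-1})$ both $\theta-1$ and $\theta^{-1}-1$ map $M$ into $M^-+(1,g)^{-1}M^-$.

Let $g_1,\dots,g_k$ generate $Z_{j+1}$. Let $M'$ be the $\Z D_j$-submodule generated by $M^-$, the groups $(1,g_i)^{-1}M^-$, and a finite generating set of $M$ over $D_{j+1}$. It is finitely generated over $D_j$, and it is invariant under the elements $(g_i,g_i^{-1})^{\pm1}$. These elements and $D_j$ generate a subgroup of finite index in $D_{j+1}$. Hence $M$ is a sum of finitely many $D_{j+1}$-translates of $M'$, each of them finitely generated over $D_j$.
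\end{proof}

\section{Applications of Theorems \ref{suff} and \ref{nec}: proof of Theorem \ref{main} and of the corollaries}\label{appl}

\subsection{Proof of Theorem \ref{main}}
Suppose that $G$ is finitely presented. By Theorem \ref{brookes} there are a normal subgroup $G_0$ of finite index in $G$ and a nilpotent normal subgroup $N$ of $G_0$ such that $G_0/N$ has class at most $2$. The group $(A\cap G_0)N$ is nilpotent by Fitting's theorem, and $[A,N]\leq A\cap G_0$. So $N$ acts nilpotently on $A$.

As $A$ has finite exponent, the image of $N$ in $Q/C_Q(A)$ is periodic, hence finite. Since $Q/C_Q(A)$ is residually finite, (i) follows. Lemma \ref{wedge}, applied to a nilpotent subgroup of finite index in $Q/C_Q(A)$, gives (ii).

Conversely, assume (i) and (ii). Passing to a subgroup of finite index that contains $A$, we may assume that $Q$ is polycyclic and that $\overline Q=Q/C_Q(A)$ has class at most $2$. By Theorem \ref{nec} the $\Z\overline Q$-module $A$ is centrally tame.

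Let $E=C_G(A)$ and let $e$ be the exponent of $A$. We have $E=AY$ with $Y$ finitely generated. The subgroup $Y\cap A$ is central in $Y$ and finitely generated as a normal subgroup, so $Y$ is polycyclic. Hence $J=[E,E]E^e=[Y,Y]Y^e$ is a polycyclic normal subgroup of $G$.

The $\Z\overline Q$-module $E/J$ is an extension of a quotient of $A$ by a finite module. A finite module is $\xi$-torsion for every $\xi\neq0$, so $E/J$ is centrally tame by Lemma \ref{torsion}(a). By Theorem \ref{suff} the group $G/J$ is finitely presented, and therefore so is $G$.

\subsection{Proof of Corollary \ref{cor-nil}}
Central tameness implies finite presentability by Theorem \ref{suff}. Finite presentability implies (a), and (a) $\Rightarrow$ (b) $\Rightarrow$ (c) by Section \ref{prel2}. In class at most $2$, (c) implies central tameness by Theorem \ref{nec}.

It remains to show that $A$ is centrally tame when $G$ is finitely presented and $Q$ has arbitrary class. Let $(H,\xi)$ be maximal with $\xi\neq0$, and let $N=\ker\xi$. If $Q/H$ is abelian, then Theorem \ref{nec} applies. Otherwise the torsion-free group $Q/N$ has class at least $3$.

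By Theorem \ref{main} there is a subgroup $Q_1$ of finite index in $Q$ such that $\gamma_3(Q_1)$ acts trivially on $A$. The group $Q_1N/N$ has the same class as $Q/N$, and the last non-trivial term of its lower central series is central in $Q/N$. So there is $h\in\gamma_3(Q_1)\cap H$ with $\xi(h)>0$. As $a=ha$ for all $a\in A$, the module $A$ is $\xi$-torsion.

\subsection{Proof of Corollary \ref{cor-sub}}
Let $Q_1$ be a subgroup of finite index and class at most $2$ in $Q/C_Q(A)$. Then $A$ is centrally tame over $Q_1$, and so is $B$ by Lemma \ref{torsion}(a). By Corollary \ref{cor-nil}, applied to $B\rtimes Q_1$, the module $B\otimes B$ is finitely generated. Hence $B$ satisfies both conditions of Theorem \ref{main}.

\subsection{An example}
Let $Q=\langle x,y\rangle$ be the Heisenberg group and $z=[x,y]$. By Lemma \ref{maximal} its non-zero maximal invariant characters are the non-zero homomorphisms to $\R$ from $Q$ and from $\langle z\rangle$.

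Let $A$ be generated by an element $a$ with $(1+x+y)a=0$. For a non-zero $\chi:Q\to\R$ the list $0,\chi(x),\chi(y)$ has a unique least or a unique greatest entry. So $A$ is $\chi$-torsion or $(-\chi)$-torsion by Lemma \ref{torsion}(b). If moreover $za=na$ for an integer $n$, then $A$ is centrally tame. This gives finitely presented groups of the kind found in \cite{R-S}.

On the other hand, in $A=\F_pQ/\F_pQ(1+x+y)$ no non-zero polynomial in $z$ annihilates $a$, because $\F_pQ$ is a domain graded by $Q/\langle z\rangle$. By Corollary \ref{cor-nil} no extension of this module by $Q$ is of type $FP_2$. So the characters defined on proper subgroups of $Q$ cannot be omitted.

\section{The proof of Theorem \ref{nec}}\label{pf-nec}

\subsection{Restriction to kernels}
In this subsection $K$ is polycyclic and $\psi:K\to\R$ is a homomorphism.

Let $\eta:K\to\R$ be a non-zero homomorphism with kernel $K_0$, and let $M=(\Z K)^r/U$. Let $U_0\subseteq(\Z K_0)^r$ consist of $0$ and the elements $\ini_\eta(u)$ with $u\in U$ and $v_\eta(u)=0$. Put
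\[
M_\eta=(\Z K_0)^r/U_0 .
\]
This is a variant of the trailing coefficient modules of Brookes and Groves. It is formed with respect to the chosen generators of $M$.

\begin{lemma}\label{large}
The following conditions are equivalent:
\begin{enumerate}
\item[(a)] $M_\eta$ is $\psi|_{K_0}$-torsion;
\item[(b)] $M$ is $(\psi+s\eta)$-torsion for all sufficiently large $s$;
\item[(c)] $M$ is $(\psi+s\eta)$-torsion for arbitrarily large $s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $e_1,\dots,e_r$ be the standard basis of $(\Z K)^r$. If (a) holds, then
\begin{equation}\label{lex}
e_i\equiv\lambda_ie_i+u_i\pmod U,\quad\hbox{where }\lambda_i\in\Z K_0,\ v_\psi(\lambda_i)>0,\ v_\eta(u_i)>0 .
\end{equation}
For large $s$ the right side has positive $(\psi+s\eta)$-value, so (b) follows from Lemma \ref{torsion}(b). Clearly (b) implies (c).

Assume (c). Choose $g_1,\dots,g_t\in U$ as in Lemma \ref{basis} for $\eta$. Define $d,d_0:(\Z K)^t\to(\Z K)^r$ by sending the basis to the $g_i$ and to the $\ini_\eta(g_i)$ respectively.

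As $\Z K$ is free over $\Z K_0$, the kernel of $d_0$ is generated by finitely many elements $\sigma_1,\dots,\sigma_l\in(\Z K_0)^t$. Each $d(\sigma_j)$ lies in $U$ and has positive $\eta$-value, so it equals $d(\tau_j)$ with $v_\eta(\tau_j)>0$. Define $b,b_0:(\Z K)^l\to(\Z K)^t$ by sending the basis to the $\sigma_j-\tau_j$ and to the $\sigma_j$ respectively. Then $db=0$ and $\operatorname{im}b_0=\ker d_0$.

Write $v=v_{\psi+s\eta}$. The maps $d_0$ and $b_0$ are induced from $K_0$, and $\eta$ is constant on each coset of $K_0$. So Lemma \ref{basis} for $(K_0,\psi)$, applied coset by coset, gives a constant $C$ that is \emph{independent of $s$} and has the following property: an element $u$ in the image of $d_0$ or of $b_0$ has a preimage of value at least $v(u)-C$. Fix $s$ as in (c) so large that $d-d_0$ and $b-b_0$ raise $v$ by at least $C+2$.

Let $u=d(y)\in U$ with $v(u)\geq0$, and suppose that $v(y)<-C-1$. Then
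\[
v(d_0(y))=v\big(u-(d-d_0)(y)\big)\geq v(y)+C+1 .
\]
Hence $d_0(y)=d_0(y')$ with $v(y')\geq v(y)+1$, and $y-y'=b_0(w)$ with $v(w)\geq v(y)-C$. The element $y-b(w)=y'+(b_0-b)(w)$ is a preimage of $u$ under $d$ of value at least $v(y)+1$. After finitely many such steps we may assume $v(y)\geq-C-1$. Then
\[
v(u-d_0(y))>0 .
\]

Apply this to $u=e_i-\lambda e_i\in U$, where $v(\lambda)>0$, and keep only the terms supported on $K_0$. We find that $e_i$ is congruent modulo $U_0$ to an element of positive $\psi$-value. Now (a) follows from Lemma \ref{torsion}(b).
\end{proof}

The next lemma replaces the extension theorem for valuations of fields, on which the abelian theory in \cite{B-G2} rests. The module is not assumed to be finitely generated over the subgroup.

\begin{lemma}\label{restrict}
Let $K_0$ be a normal subgroup of $K$ with $K/K_0$ free abelian. If a $\Z K$-module $M$ is $(\psi+\chi)$-torsion for every $\chi\in\Hom(K/K_0,\R)$, then $M$ is $\psi|_{K_0}$-torsion.
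\end{lemma}

\begin{proof}
By induction on the rank we may assume that $K_0$ is the kernel of an epimorphism $\eta:K\to\Z$. Let $m\in M$. Apply Lemma \ref{large} and (\ref{lex}) to the cyclic module $\Z Km$ and to $\pm\eta$. We get $s_0>0$ and $\lambda_\pm\in\Z K$ such that
\[
m=\lambda_\pm m,\qquad v_{\pm\eta}(\lambda_\pm)\geq0,\qquad v_{\psi\pm s_0\eta}(\lambda_\pm)>0 .
\]

By compactness of $[-s_0,s_0]$ there are $\delta>0$ and elements $\lambda_s$ for $s\in\R$, only finitely many of them distinct, such that $m=\lambda_sm$ and $v_{\psi+s\eta}(\lambda_s)\geq\delta$. We take $\lambda_s=\lambda_\pm$ whenever $\pm s\geq s_0$. Let $J\geq 1$ bound $|\eta|$ on the supports of these elements, and put
\[
\epsilon=\frac{\delta}{2J^2},\qquad R=\frac{s_0}{2\epsilon}+J,\qquad f(g)=\psi(g)-\epsilon\,\eta(g)^2 .
\]

Let $g\in K$ with $|\eta(g)|\leq R$, and set $s=-2\epsilon\eta(g)$. Then $gm=g\lambda_sm$, and for $h$ in the support of $\lambda_s$ we have
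\[
f(gh)-f(g)=(\psi+s\eta)(h)-\epsilon\,\eta(h)^2\geq\delta/2 .
\]
Also $|\eta(gh)|\leq R$, because $\eta(g)\eta(h)\leq 0$ whenever $|\eta(g)|\geq R-J$.

Iterating, we write $gm$ as a combination of elements $g'm$ with $|\eta(g')|\leq R$ and $\psi(g')$ arbitrarily large. Let $\eta(x)=1$. By Lemma \ref{torsion}(b), the $\Z K_0$-module generated by the $x^jm$ with $|j|\leq R$ is $\psi|_{K_0}$-torsion, and it contains $m$.
\end{proof}

\subsection{Proof of Theorem \ref{nec}}
The module $A$ has a finite filtration whose factors are quotients of $A/pA$. By Lemma \ref{torsion}(a) we may therefore assume $pA=0$.

Regard $M=A\otimes A$ as a module over $Q\times Q$. Let $m_1,\dots,m_r$ generate it over the diagonal subgroup $\Delta$. For $H\leq L\leq Q$ put
\[
D_L=\{(g,g')\in L\times L\mid g'^{-1}g\in H\}.
\]
Since $Q/H$ is abelian, each $D_L$ is normal in $Q\times Q$. Moreover every homomorphism $D_L\to\R$ that vanishes on $D_H=H\times H$ is invariant under $Q\times Q$.

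Since $\xi$ is invariant, the formula
\[
\psi(g,g')=\xi(g'^{-1}g)
\]
defines a homomorphism $D_Q\to\R$, which vanishes on $\Delta$. For $c\in Q$, in the notation of Lemma \ref{torsion}(c), we have
\begin{equation}\label{shift}
\psi^{(c,1)}=\psi+\eta_c,\qquad\hbox{where }\eta_c(g,g')=\xi(g^{-1}cgc^{-1}).
\end{equation}
The homomorphism $\eta_c$ vanishes on $H\times H$.

Choose $\theta\in D_Q$ with $\psi(\theta)>0$. Writing each $\theta^{-1}m_i$ as a $\Z\Delta$-combination of the $m_j$, we see from Lemma \ref{torsion}(b) that $M$ is $\psi$-torsion over $D_Q$.

\medskip
{\bf Claim.} {\it If $L\neq H$ and $M$ is $\psi$-torsion over $D_L$, then $M$ is $\psi$-torsion over $D_{L'}$ for some $H\leq L'<L$ with $L/L'$ infinite.}

\medskip
{\bf Proof of the Claim.} By Lemma \ref{maximal} the subgroup $L$ is not central modulo $\ker\xi$. So there is $c\in Q$ such that $\eta=\eta_c|_{D_L}$ is non-zero. Its kernel has the form $D_{L'}$, and $D_L/D_{L'}\simeq L/L'$ is a non-trivial free abelian group.

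Let $M'$ be the $\Z D_L$-module generated by $m_1,\dots,m_r$, so that $M$ is the sum of the $\Delta$-translates of $M'$. Let $\chi\in\Hom(D_L/D_{L'},\R)$. The homomorphism $\psi+\chi$ of $D_L$ is invariant under $\Delta$. Hence Lemma \ref{torsion} and (\ref{shift}) show that, for every $n\in\Z$,
\begin{equation}\label{equiv}
\begin{split}
M'\hbox{ is }(\psi+\chi+n\eta)\hbox{-torsion}&\iff M\hbox{ is }(\psi+\chi+n\eta)\hbox{-torsion}\\
&\iff M\hbox{ is }(\psi+\chi)\hbox{-torsion}.
\end{split}
\end{equation}

Taking $\chi=0$ and using Lemma \ref{large}, we find that $M'_\eta$ is $\psi$-torsion over $D_{L'}$. For arbitrary $\chi$, the homomorphisms $\psi+\chi$ and $\psi$ agree on $D_{L'}$. So Lemma \ref{large}, now applied to $\psi+\chi$, shows that $M'$ is $(\psi+\chi+n\eta)$-torsion for large $n$. By (\ref{equiv}) the module $M$ is $(\psi+\chi)$-torsion for every $\chi$. The Claim follows from Lemma \ref{restrict}.

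\medskip
Each application of the Claim lowers the rank of $L/H$. Hence $M$ is $\psi$-torsion over $H\times H$, where $\psi(h,h')=\xi(h)-\xi(h')$.

Suppose that $A$ is neither $\xi$-torsion nor $(-\xi)$-torsion. Then there are $a,a'\in A$ and $\F_p$-linear forms $f,f'$ on $A$ such that
\[
f(a)=f'(a')=1,\qquad f(ha)=0\hbox{ if }\xi(h)>0,\qquad f'(h'a')=0\hbox{ if }\xi(h')<0 .
\]
The element $a\otimes a'$ is a combination of elements $ha\otimes h'a'$ with $\xi(h)>\xi(h')$. In each of them $\xi(h)>0$ or $\xi(h')<0$. Applying $f\otimes f'$ gives $1=0$, a contradiction. \qed

\section{The proof of Theorem \ref{suff}}\label{pf-suff}

As in \cite{B-S}, we derive the commutation of distant conjugates of the generators of $A$ from that of nearer ones. We first describe the derivations combinatorially. Then we construct a function on $Q$ that they decrease, and finally we carry them out in a finitely presented group.

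If $Q$ is finite then $G$ is polycyclic, so assume that $Q$ is infinite.

\subsection{Reduction schemes}\label{schemes}
Fix a finite subset $\overline X$ of $A$. A \emph{rule} is a finite non-empty set $\Lambda\subseteq Q$ such that each $x\in\overline X$ is an integral combination of the elements $\lambda x$ with $\lambda\in\Lambda$.

A \emph{scheme} is a finite list of pairs in $Q\times Q$ obtained from the single pair $(1,1)$ by finitely many steps. Each step chooses a rule $\Lambda$ and replaces one entry $(\mu,\nu)$ either by all the pairs $(\mu\lambda,\nu)$ or by all the pairs $(\mu,\nu\lambda)$, where $\lambda\in\Lambda$. For a scheme $\Sch$ and $q\in Q$ put
\[
\Sch(q)=\{\mu^{-1}q\nu\mid(\mu,\nu)\in\Sch\}.
\]

We say that $q$ \emph{reduces to} $Y\subseteq Q$ if $\Sch(q)\subseteq Y$ for some scheme $\Sch$. Schemes can be substituted into one another. So if $q$ reduces to $Y$ and every element of $Y$ reduces to $Y'$, then $q$ reduces to $Y'$.

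Let $H$ be normal in $Q$ and let $\varphi$ be a $Q$-invariant homomorphism from $H$ to a real vector space. For $h\in H$ we have
\begin{equation}\label{transl}
\mu^{-1}(qh)\nu=(\mu^{-1}q\nu)(\nu^{-1}h\nu)\quad\hbox{and}\quad\varphi(\nu^{-1}h\nu)=\varphi(h).
\end{equation}
Thus a reduction of $q$ gives a reduction of $qh$ in which all values of $\varphi$ are shifted by $\varphi(h)$.

For an invariant character $(H,\xi)$ write $H_{\xi\leq t}=\{h\in H\mid\xi(h)\leq t\}$, and consider the following property.

\medskip
$\mathcal P(H,\xi)$: {\it there is a finite set $U\subseteq Q$ such that every $q\in Q$ reduces to $UH_{\xi\leq0}$.}

\begin{lemma}\label{push}
Let $\varphi:H\to\R^k$ be a $Q$-invariant homomorphism and let $\Theta$ be a non-empty compact set of unit vectors. Suppose that for every $\theta\in\Theta$ the character $\varphi_\theta=\langle\theta,\varphi\rangle$ is non-zero and $\mathcal P(H,\varphi_\theta)$ holds.

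Then there is a finite set $U_0\subseteq Q$ with the following property. For every finite $U\subseteq Q$ with $U_0\subseteq UH$ and every $\kappa>0$, there are a constant $C$ and a finite family of schemes such that, for all $\theta\in\Theta$, $u\in U$ and $h\in H$, one of these schemes reduces $uh$ to
\[
\{u'h'\mid u'\in U,\ h'\in H,\ \|\varphi(h')-\varphi(h)\|\leq C,\ \langle\theta,\varphi(h')-\varphi(h)\rangle<-\kappa\}.
\]
\end{lemma}

\begin{proof}
Choose a finite set $U_0$ such that every element of $Q$ reduces to $U_0H$. Fix $\theta$ and $u$, and let $U_\theta$ be given by $\mathcal P(H,\varphi_\theta)$.

There is $t$ such that every element of the finite set $U_\theta$ reduces to $UH_{\varphi_\theta\leq t}$. By (\ref{transl}) the same holds for every element of $U_\theta H_{\varphi_\theta\leq0}$, and hence for every element of $Q$. Apply this to $uh_0$, where $h_0\in H$ and $\varphi_\theta(h_0)>t+\kappa$, and shift by $h_0^{-1}$. We obtain a scheme that reduces $u$ to a finite set of elements $u'h'$ with $\varphi_\theta(h')<-\kappa$.

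The same scheme works for all unit vectors near $\theta$. By compactness finitely many schemes suffice for all $\theta$ and $u$, and (\ref{transl}) gives the statement for $uh$.
\end{proof}

We use the lemma together with an elementary estimate. Suppose that $\|y-w\|=r\geq\max\{1,C^2\}$ and $\theta=(y-w)/r$. If $\|y'-y\|\leq C$ and $\langle\theta,y'-y\rangle\leq-2$, then
\begin{equation}\label{pyth}
\|y'-w\|^2\leq r^2-4r+C^2\leq(r-1)^2 .
\end{equation}
This combination of compactness and Euclidean geometry comes from \cite{B-S,B-R}. In the next proof we push towards a half-line, as Kochloukova and Mendon\c{c}a \cite{K-M} do in comparing a character with all of its extensions.

\begin{prop}\label{allP}
If $A$ is centrally tame, then $\mathcal P(H,\xi)$ holds for every invariant character $(H,\xi)$ of $Q$.
\end{prop}

\begin{proof}
By the maximal condition on subgroups, we may assume the result for all normal subgroups that properly contain $H$.

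Suppose first that $(H,\xi)$ is not maximal. As $Q$ is nilpotent, $\xi$ has an invariant extension $\xi^+$ to a subgroup $H^+=\langle H,y\rangle$, where $y\notin H$ is central modulo $H$. If $H^+/H$ is finite, then $H^+_{\xi^+\leq0}\subseteq YH_{\xi\leq0}$ for a finite set $Y$, and $\mathcal P(H,\xi)$ follows from $\mathcal P(H^+,\xi^+)$.

Otherwise let $\eta:H^+\to\Z$ have kernel $H$ and satisfy $\eta(y)=1$. It is invariant, so we may assume $\xi^+(y)=0$. If $\xi=0$, put $\varphi=\eta$, $W=\{0\}\subseteq\R$ and $\Theta=\{\pm1\}$. If $\xi\neq0$, put
\[
\varphi=(\xi^+,\eta),\qquad W=\{(t,0)\mid t\leq0\},\qquad\Theta=\{\theta\in S^1\mid\theta_1\geq0\}.
\]
In both cases Lemma \ref{push} applies to $H^+$, and we use it with $U=U_0$ and $\kappa=2$.

Let $h\in H^+$ with $\varphi(h)\notin W$, and let $w$ be the point of $W$ nearest to $\varphi(h)$. The direction of $\varphi(h)-w$ belongs to $\Theta$. By (\ref{pyth}) we can therefore decrease the distance to $W$ by $1$ as long as it exceeds a fixed constant $R$. Hence every element of $Q$ reduces to
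\[
U_0\{h\in H^+\mid|\eta(h)|\leq R,\ \xi^+(h)\leq R\}.
\]
This set lies in $U'H_{\xi\leq0}$ for some finite set $U'$, which proves $\mathcal P(H,\xi)$.

In particular $\mathcal P(H,0)$ holds, since either $(H,0)$ is not maximal or $H=Q$. Let $U$ be a corresponding finite set.

Now let $(H,\xi)$ be maximal with $\xi\neq0$. By central tameness there is a rule $\Lambda\subseteq H$ on which $\xi$ is everywhere negative or everywhere positive. In the first case $uh$ reduces to $uh\Lambda$. In the second it reduces to $\Lambda^{-1}uh=u(u^{-1}\Lambda^{-1}u)h$. In either case the value of $\xi$ on the factor in $H$ drops by a definite amount. Iterating, we reduce every element of $UH$ to $UH_{\xi\leq0}$.
\end{proof}

\subsection{A weight function on $Q$}\label{weight}
Let $Z_0$ be the torsion subgroup of $Q$. Let $\mathbf Q$ be the real Mal'cev completion of $Q/Z_0$, with Lie algebra $\mathfrak q$. We do not distinguish in notation between an element of $Q$ and its image in $\mathbf Q$. The image of $Q$ is a cocompact lattice.

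\begin{prop}\label{N}
Suppose that $A$ is centrally tame. There are a finite family $\mathcal F$ of schemes and a function $N:Q\to\Z_{\geq0}$ with finite fibres that have the following properties.
\begin{enumerate}
\item[(a)] For all but finitely many $q$ there is $\Sch\in\mathcal F$ such that $N(q')<N(q)$ for every $q'\in\Sch(q)$.
\item[(b)] Let $\mathcal K\subseteq\mathbf Q$ be compact. For all but finitely many $q$ we have $N(q')<N(q)$ for every $q'\in Q$ of the form
\[
q'=k_1\exp\big(t\log(k_2qk_3)\big)k_4,\qquad k_i\in\mathcal K,\quad 0\leq t\leq 1/2 .
\]
\end{enumerate}
\end{prop}

\begin{proof}
Let $Z_0<Z_1<\dots<Z_c=Q$ be the preimage of the upper central series of $Q/Z_0$. Write $\mathfrak q=V_1\oplus\dots\oplus V_c$ so that $V_1\oplus\dots\oplus V_j$ is the Lie algebra of $Z_j$, and give each $V_j$ a Euclidean norm. For $g\in\mathbf Q$ let $g_j$ be the component of $\log g$ in $V_j$.

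By the Baker-Campbell-Hausdorff formula, $(gh)_j-g_j-h_j$ is a polynomial in the components $g_i,h_i$ with $i>j$, and it vanishes if $h\in Z_j$. In particular $h\mapsto h_j$ is a $Q$-invariant homomorphism from $Z_j$ onto a lattice in $V_j$. By Proposition \ref{allP}, Lemma \ref{push} applies to it with $\Theta$ the whole unit sphere. Let $U^{(j)}_0$ be the resulting finite set.

We choose constants $R_c,R_{c-1},\dots,R_1$ in this order. Each $R_i$ is taken at least as large as $\|u_i\|$ for all $u\in\bigcup_jU_0^{(j)}$. Once $R_i$ is chosen for all $i>j$, the set
\[
E_j=\{q\in Q\mid\|q_i\|\leq R_i\hbox{ for all }i>j\}
\]
has the form $UZ_j$ with $U$ finite, and it contains $U_0^{(j)}$. Apply Lemma \ref{push} with $\kappa=2+2\max_{u\in U}\|u_j\|$, and then (\ref{pyth}) with $w=0$. We obtain a finite family $\mathcal F_j$ of schemes and a constant $R_j$ such that each $q\in E_j$ with $\|q_j\|>R_j$ is reduced, by a member of $\mathcal F_j$, to
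\[
\{q'\in E_j\mid\|q'_j\|\leq\|q_j\|-1\}.
\]

Let $\mathcal F=\bigcup_j\mathcal F_j$. For an integer $b\geq2$, to be specified, define
\[
n_j(q)=\max\{0,\lceil\|q_j\|-R_j\rceil\},\qquad N_c=n_c,\qquad N_j=n_j+b^{N_{j+1}},\qquad N=N_1 .
\]
Then $N_j\geq n_i$ for all $i\geq j$, so $N$ has finite fibres. There is a polynomial $f$ with non-negative coefficients, independent of $b$, such that
\[
n_i(\mu^{-1}q\nu)\leq n_i(q)+f(N_{i+1}(q))
\]
for all $i<c$, all $q$ and all pairs $(\mu,\nu)$ occurring in $\mathcal F$. Choose $b$ so that $b^m-b^{m-1}>f(m)$ for every integer $m\geq1$.

(a) For all but finitely many $q$ some $n_j(q)$ is positive. Take the largest such $j$ and the corresponding scheme $\Sch\in\mathcal F_j$. For $q'\in\Sch(q)$ we have $N_j(q')<N_j(q)$. If $N_{i+1}(q')<N_{i+1}(q)=m$, then
\[
N_i(q')\leq n_i(q)+f(m)+b^{m-1}<N_i(q).
\]
Hence $N(q')<N(q)$.

(b) Let $q'$ be as in the statement. There is a polynomial $f'$ with non-negative coefficients, depending on $\mathcal K$, such that
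\[
n_j(q')\leq\tfrac12n_j(q)+f'(N_{j+1}(q)),
\]
where for $j=c$ the last term is read as a constant. In particular a bound on $N_j(q)$ gives a bound on $N_j(q')$.

We show by downward induction on $j$ that $N_j(q')<N_j(q)$ whenever $N_j(q)$ is large enough. This is clear for $j=c$. Let $j<c$ and $m=N_{j+1}(q)$. There is $m_0$ such that for $m\geq m_0$ we have both $N_{j+1}(q')<m$ and $b^m-b^{m-1}>f'(m)$. In this case $N_j(q')<N_j(q)$ as in (a). For $m<m_0$ there is a constant $C'$ such that
\[
N_j(q')\leq\tfrac12n_j(q)+C'\leq\tfrac12N_j(q)+C' ,
\]
and this is less than $N_j(q)$ once $N_j(q)>2C'$.
\end{proof}

\subsection{Proof of Theorem \ref{suff}}
Let $F$ be a free group of finite rank mapping onto $G$, and let $\pi:F\to Q$ be the induced map. Choose lifts $\ell(q)\in F$ of the elements $q\in Q$, with $\ell(1)=1$.

Fix a left-invariant Riemannian metric $d$ on $\mathbf Q$ and put $|g|=d(1,g)$. Scale it so that every point is at distance less than $1$ from $Q$, and so that $|\pi(s)|\leq1$ for each free generator $s$.

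Let $X\subseteq\ker\pi$ be a finite set that normally generates $\ker\pi$ and contains the following elements:
\begin{itemize}
\item $\ell(u)\ell(u')\ell(uu')^{-1}$ for $u,u'\in Q$ with $|u|,|u'|\leq3$;
\item $s\,\ell(\pi(s))^{-1}$ for $s$ a free generator or the inverse of one.
\end{itemize}
Let $\overline X$ be the image of $X$ in $A$, and take $\mathcal F$ and $N$ from Proposition \ref{N}. Choose $D\geq3$ with $|\mu|,|\nu|\leq D$ for all pairs $(\mu,\nu)$ occurring in $\mathcal F$. Let $E$ be the finite set of exceptions to parts (a) and (b) of that proposition, where $\mathcal K=\{g\mid|g|\leq D\}$.

Since the extension need not split, we must control the dependence of a conjugate on the conjugating word. We do this with words that follow one-parameter subgroups.

A \emph{segment} is a path $\sigma(t)=g\exp(tY)$, $t\in[\alpha,\beta]$, where $g\in\mathbf Q$ and $Y\in\mathfrak q$. Up to affine reparametrization it is determined by its endpoints. A \emph{chain} along $\sigma$ is a sequence $(t_0,v_0),\dots,(t_k,v_k)$ such that
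\[
\alpha=t_0\leq\dots\leq t_k=\beta,\qquad v_i\in Q,\qquad d(v_i,\sigma(t_i))<1,
\]
and each $\sigma|_{[t_{i-1},t_i]}$ has length less than $1$. Every segment has a chain, and in a chain $|v_{i-1}^{-1}v_i|<3$. If $|\sigma(\alpha)|\leq D$ and $d(\sigma(\beta),q)\leq D$, we call
\[
\ell(v_0)\,\ell(v_0^{-1}v_1)\cdots\ell(v_{k-1}^{-1}v_k)\,\ell(v_k^{-1}q)\in F
\]
a \emph{$q$-word}. It is \emph{exact} if $\sigma$ runs from $1$ to $q$, $v_0=1$ and $v_k=q$.

For $q\in E$ all the segments involved lie in one compact set. So there is $D'\geq D+3$ such that, for $q\in E$, the images in $Q$ of all factors of a $q$-word, and of all its terminal products of factors, have norm at most $D'$.

Let $\Gamma$ be the quotient of $F$ by the following finitely many relations, all of which hold in $G$.
\begin{enumerate}
\item[(R1)] For $|u|,|u'|\leq D'$ the elements $\ell(u)\ell(u')\ell(uu')^{-1}$ and $\ell(uu')^{-1}\ell(u)\ell(u')$ commute with $X$.
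\item[(R2)] For $q\in E$ the sets $X$ and $\ell(q)X\ell(q)^{-1}$ commute elementwise.
\item[(R3)] Fix a construction of each scheme in $\mathcal F$. For every step that replaces $(\mu,\nu)$ by the pairs $(\mu,\nu\lambda)$, and every $x\in X$, we impose a relation expressing $\ell(\nu)x\ell(\nu)^{-1}$ as a product of powers of the elements $\ell(\nu\lambda)x\ell(\nu\lambda)^{-1}$. For the steps in the first coordinate we do the same, using the lifts $\ell(\mu^{-1})^{-1}$ in place of $\ell(\mu)$.
\end{enumerate}

From now on we compute in $\Gamma$. Let $Z$ be the centralizer of $X$. Call $w$ \emph{good} if $wXw^{-1}\subseteq Z$, or equivalently $w^{-1}Xw\subseteq Z$. This property depends only on the double coset $ZwZ$.

\medskip
{\bf Claim.} {\it For every $q\in Q$ all $q$-words are good.}

\medskip
{\bf Proof of the Claim.} If $q\in E$, then applying (R1) from right to left shows that every $q$-word lies in $\ell(q)Z$. It is good by (R2). Let $q\notin E$, and assume the Claim for all $q'$ with $N(q')<N(q)$.

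We first show that all $q$-words lie in one double coset. Parametrize their segments by $[0,1]$, and consider the effect on the word $w$ of inserting one entry $(t,v)$ in a chain. If the entry is inserted at the beginning or at the end, then by (R1) $w$ is multiplied on the left or on the right by an element of $Z$.

Suppose that it is inserted between the entries with indices $i$ and $i+1$. Write $w=w_1w_2$, where $w_1$ is the product of the factors that precede $\ell(v_i^{-1}v_{i+1})$. The new word is
\begin{equation}\label{insert}
w_1xw_2=(w_1xw_1^{-1})\,w=w\,(w_2^{-1}xw_2)\qquad\hbox{for some }x\in X .
\end{equation}
Here $w_1$ is a $v_i$-word for the segment $\sigma|_{[0,t_i]}$, and $w_2$ is a $(v_i^{-1}q)$-word for the segment $v_i^{-1}\sigma|_{[t_i,1]}$.

Write $\sigma(0)=g$, $\sigma(1)=qk$ and $v_i=\sigma(t_i)k'$, with $g,k,k'\in\mathcal K$. With $Y=\log(g^{-1}qk)$ we have
\[
v_i=g\exp(t_iY)k',\qquad v_i^{-1}q=k'^{-1}\exp((1-t_i)Y)k^{-1}.
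\]
By Proposition \ref{N}(b), $N(v_i)<N(q)$ if $t_i\leq1/2$, and $N(v_i^{-1}q)<N(q)$ otherwise. So $w_1$ or $w_2$ is good, and by (\ref{insert}) the new word lies in $ZwZ$.

Two chains along the same segment have a common refinement, so the double coset depends only on the segment. A chain along $\sigma$ is also a chain along every segment whose endpoints are close enough to those of $\sigma$. The endpoints range over a product of two metric balls, which is connected. Hence all $q$-words lie in one double coset.

It remains to find one good $q$-word. Let $w$ be an exact one, and take $\Sch$ from Proposition \ref{N}(a). For $(\mu,\nu)\in\Sch$ the element $\ell(\mu^{-1})w\ell(\nu)$ is a $(\mu^{-1}q\nu)$-word, for the chain translated by $\mu^{-1}$. So it is good by the inductive hypothesis. In other words,
\[
\ell(\mu^{-1})^{-1}X\ell(\mu^{-1})\quad\hbox{commutes with}\quad w\,\ell(\nu)X\ell(\nu)^{-1}w^{-1}.
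\]
By (R3) this property passes backwards through the construction of $\Sch$ to the pair $(1,1)$. Thus $w$ is good, and the Claim is proved.

\medskip
We now deduce that every element of $\Gamma$ is good. Call a $q$-word \emph{short} if $\sigma(0)=1$, $v_0=1$ and $d(\sigma(1),q)\leq1$.

Repeat the comparison argument with short words only, keeping the first entry of every chain fixed. Since $d(\sigma(1),q)\leq1$, an insertion at the end now also has the form (\ref{insert}), with $w_1$ a $v_k$-word. All the words $w_1$ are good by the Claim. Hence all short $q$-words lie in a single coset $Zw$, where we may take $w$ exact.

Let $s$ be a free generator or the inverse of one, and let $w$ be an exact $q$-word. Since $w$ is good and $s\,\ell(\pi(s))^{-1}\in X$, we have $ws\in Zw\ell(\pi(s))$. Moreover $w\ell(\pi(s))$ is a short $q\pi(s)$-word. By induction on word length, every element of $\Gamma$ lies in $Zw$ for some exact word $w$, and so is good.

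Therefore the normal closure of $X$ in $\Gamma$, which is the kernel of $\Gamma\to Q$, is abelian. The finitely presented group $\Gamma$ is thus abelian-by-nilpotent, and it satisfies the maximal condition on normal subgroups by \cite{Hall}. As $G$ is a quotient of $\Gamma$, it is finitely presented. \qed

\end{document}
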